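\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{booktabs,array,tabularx,float,enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\newcolumntype{L}{>{\raggedright\arraybackslash}X}
\setlist{itemsep=2pt,topsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\last}{\operatorname{last}}

\title{Two-dimensional range LIS in polylogarithmic query time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We preprocess $n$ positively weighted points deterministically, in $\widetilde O(n)$ time and $O(n\log^3 n)$ space, so that the maximum weight of a strictly increasing chain in any axis-parallel rectangle is found in $O(\log^3 n)$ time. An optimal chain of $\ell$ points is listed in $O(\ell)$ further time. These bounds are optimal up to polylogarithmic factors. The best earlier structure of near-linear size required unit weights and spent $O((1+\ell)\log^3 n)$ time even on the length alone, and the best bound for $n$ exact score queries was $\widetilde O(n^{3/2})$. The main step is a test that discards one of three ranges of crossing heights using only near-linear stored information. As a consequence we obtain an edit distance oracle with polylogarithmic query time whose preprocessing is near-linear in the size of the alignment grid. The same method gives an exact distance oracle for undirected planar graphs with $O(n\log^2 n)$ space and $O(\log^3 n)$ query time.
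\end{abstract}

\section{Introduction}
In two-dimensional range LIS we are given weighted points in the plane, and a query asks for a heaviest strictly increasing chain inside a rectangle. Its weight is the \emph{score}. When only one coordinate is restricted, near-linear preprocessing and polylogarithmic queries are known for lengths~\cite{tiskin}, for reporting~\cite{ggk} and for weights~\cite{korogi,km}. For rectangles and unit weights, Karthik and Rahul~\cite{kr} answer $n$ queries in randomized $\widetilde O(n^{3/2})$ time plus the output size. Di Gravina and Di Gregorio~\cite[Theorem 2.1]{dd} achieve near-linear preprocessing, with a query time proportional to the optimum length. That length can be $\Theta(n)$, and their argument needs unit weights. For scores, weighted or not, their best worst-case batch exponent is $3/2$~\cite[Theorem 5.2]{dd}. We remove both the dependence on the optimum and the restriction on the weights, which brings the exponent down to one. The space bound is that of~\cite{dd}; the preprocessing time has six more logarithmic factors.

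After a split at a vertical line, a query amounts to finding the best height at which to cross that line, as in~\cite{kr}. Point location in planar Voronoi diagrams~\cite{gmww,lp,cgmw} can narrow such a choice to two candidates. Used recursively, it doubles the number of candidates at each level, and this causes the $n^{o(1)}$ factors in the known distance oracles. Our new ingredient, Lemma~\ref{lem:test}, prevents the doubling by combining one point location on each side of the line.

\paragraph{Notation.} We follow~\cite{dd}: a batch has $Q$ queries and total output size $K$, and $N=n+Q$, $\lambda=\log_2(2+n)$. A single reported chain has $\ell$ points. Polylogarithmic factors are hidden by $\widetilde O$.

\paragraph{Model.} All algorithms are deterministic and all bounds are worst-case. We work on a word RAM in which a weight occupies one word, and weights are added, subtracted and compared exactly in constant time. Coordinates are replaced by distinct ranks as in~\cite{dd}: equal first coordinates are ordered by decreasing second coordinate, and then equal second coordinates by decreasing first rank. Strict chains are unaffected, and rectangles are translated by binary search.

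Tables~\ref{tab:lis} and~\ref{tab:oracles} compare the results with earlier work. We do not improve the bounds of~\cite{dd} for inputs with many colors.

\begin{table}[H]
\centering\small\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\linewidth}{@{}LLL@{}}
\toprule
Problem & Previous bound~\cite{dd} & This work\\
\midrule
Unit weights, one length query & $O((1+\ell)\lambda^3)$ & $O(\lambda^3)$\\
Unit weights, one reporting query & $O((1+\ell)\lambda^3)$ & $O(\lambda^3+\ell)$\\
Weighted, one score query & $\widetilde O(\varepsilon^{-2})$, factor $1+\varepsilon$ & $O(\lambda^3)$, exact\\
Batch of exact scores & $\widetilde O(n\sqrt Q+Q)$ & $\widetilde O(N)$\\
Weighted batch, reporting & $\widetilde O(n\sqrt Q+Q)+O(K)$ & $\widetilde O(N)+O(K)$\\
\bottomrule
\end{tabularx}
\caption{Rectangle queries. The first three rows assume $\widetilde O(n)$ preprocessing.}
\label{tab:lis}
\end{table}

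\begin{table}[H]
\centering\small\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\linewidth}{@{}LLL@{}}
\toprule
Problem & Previous (space, query) & This work\\
\midrule
Substring alignment, grid of size $n$ & $(n^{1+o(1)},\widetilde O(1))$ or $(\widetilde O(n),n^{o(1)})$~\cite{cgmw} & $(O(n\lambda^3),O(\lambda^3))$\\
Distances in undirected planar graphs & $(n^{1+o(1)},\widetilde O(1))$ or $(\widetilde O(n),n^{o(1)})$~\cite{lp,jacm,mp} & $(O(n\lambda^2),O(\lambda^3))$\\
\bottomrule
\end{tabularx}
\caption{Exact oracles. The earlier ones are built in $n^{1+o(1)}$ time~\cite{cgmw,mp}, and those in the second row also allow directed graphs. Ours are built in $\widetilde O(n)$ time and in polynomial time, respectively.}
\label{tab:oracles}
\end{table}

\section{Weighted 2D range LIS by interval elimination}\label{sec:main}
\begin{theorem}\label{thm:main}
For $n$ points with positive weights, a data structure of size $O(n\lambda^3)$ can be built deterministically in $O(n\lambda^9)$ time that returns the exact score of any rectangle in $O(\lambda^3)$ time, and an optimal chain in $O(\lambda^3+\ell)$ time. A batch therefore takes $O(n\lambda^9+Q\lambda^3+K)$ time, with $K=0$ for scores.
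\end{theorem}

\subsection{Profiles across a cut}
\paragraph{Position decomposition.} Take a balanced binary tree on the columns. A query spanning at most one column is trivial. Any other query is handled at the lowest common ancestor of its extreme columns, where it crosses the vertical \emph{cut} between the two children. Until the proof of Theorem~\ref{thm:main} we fix one such tree node and let $n$ be its number of points, with heights renumbered $1,\dots,n$. The \emph{sites} are $Y=\{0,\dots,n\}$. The \emph{canonical intervals} are the nodes of a balanced binary tree on $Y$.

On each side, number the columns $1,2,\dots$ away from the cut. A \emph{corner} $a=(x,z)$ of that side has a \emph{depth} $x(a)=x$, which is zero or a column number, and a \emph{height} $z(a)=z\in Y$. Let $W$ exceed the total weight. The \emph{profile} of a right corner is the function on $Y$ given by
\[
g_{x,z}(y)=\begin{cases}\text{best chain weight in columns $1,\dots,x$ and heights $(y,z]$}&y\le z,\\ -W(y-z)&y>z.\end{cases}
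\]
The profile $f_{x,z}(y)$ of a left corner uses the heights $(z,y]$ if $z\le y$, and is $-W(z-y)$ otherwise. A query with left corner $p$ and right corner $q$, where $z(p)\le z(q)$, has score
\begin{equation}\label{eq:query}
\max_{y\in Y}\ \bigl(f_p(y)+g_q(y)\bigr).
\end{equation}
Indeed, every feasible chain splits at a site of $[z(p),z(q)]$, two chains split at such a site concatenate, and all other sites give negative sums. We describe the right side first.

\begin{lemma}[Monotone differences]\label{lem:monge}
The value $g_{x,z}(y)$ is nondecreasing in $x$ and in $z$. If $x'\le x$ and $z'\ge z$, then $g_{x',z'}-g_{x,z}$ is a nondecreasing function on $Y$.
\end{lemma}
\begin{proof}
This is the usual path exchange. Let the point in column $x$ have height $\eta_x$ and weight $w_x$. Join neighboring corners by rightward and upward arcs of weight zero and downward arcs of weight $-W$. Add the diagonals $(x-1,\eta_x-1)\to(x,\eta_x)$ of weight $w_x$. An avoidable downward arc costs more than all diagonals can gain. Hence $g_a(y)$ is the maximum weight of a path from $(0,y)$ to $a$, and some optimal path makes all its downward moves first. The first claim follows.

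For $y<y'$, take such paths from $(0,y)$ to $(x',z')$ and from $(0,y')$ to $(x,z)$. The second has a vertex of depth $x'$ and height at most $z\le z'$, so the two paths share a vertex by planarity. Swapping their tails gives $g_{x',z'}(y)+g_{x,z}(y')\le g_{x',z'}(y')+g_{x,z}(y)$.
\end{proof}

We say that a corner $b$ \emph{supports} $a$ at $y$ if $g_a-g_b$ attains its minimum over $Y$ at $y$. For fixed $y$ this relation is transitive. Two corners or functions \emph{agree on} an interval if their difference (of profiles, for corners) is constant there. Support at every site of an interval implies agreement on it.

\paragraph{Anchors.} We next express all profiles through $O(n\lambda)$ of them. This is a variant of Korogi's envelope construction~\cite{korogi} and of its three-sided form~\cite[Theorem 5.1]{dd}. For each column $x$, partition $Y$ into $O(\lambda)$ \emph{parts}: the singleton $\{\eta_x\}$ and the siblings of the canonical intervals containing $\eta_x$. The \emph{anchors} are the corners $(x,\max E)$, for all parts $E$ of all columns $x$, together with the corners of depth zero.

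For a canonical interval $E$ put $\last(x,E)=(x',\max E)$, where $x'\le x$ is the last column with $\eta_{x'}\in E$, or zero if there is none. This is an anchor, since for $x'>0$ the interval $E$ is a union of parts of column $x'$. We have
\begin{align}
g_{x,e}&=\max\{g_{x,\alpha-1}+w_E,\ g_{\last(x-1,E)}\}&&\text{for each part $E=[\alpha,e]$ of column $x$},\label{eq:anchor}\\
g_{x,z}&=\max_E\ g_{\last(x,E)}&&\text{for each corner $(x,z)$}.\label{eq:corner}
\end{align}
In~\eqref{eq:anchor}, $w_E=w_x$ if $E=\{\eta_x\}$ and $w_E=0$ otherwise, and the first term is absent if $\alpha=0$. In~\eqref{eq:corner}, $E$ ranges over the canonical decomposition of $[0,z]$. No term exceeds the left side, by the arcs of the grid above and the identity $g_{x,\eta_x-1}=g_{x-1,\eta_x-1}$. If the optimal chain is nonempty, its last point selects a term attaining equality. If it is empty, or the site is above the corner, then the term of the same height as the left side attains equality.

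\paragraph{Traces and roots.} Fix a site $y$. An anchor of positive depth \emph{steps} to the anchor attaining the maximum in~\eqref{eq:anchor} at $y$, preferring the second on ties. The two steps have weights $w_E$ and $0$. By Lemma~\ref{lem:monge}, the first is taken on a prefix of $Y$ and the second on the remaining suffix. The anchor $(0,z)$ steps to $(0,z-1)$ with weight $0$ if $z>y$, and to $(0,z+1)$ with weight $-W$ if $z<y$. The steps from an anchor $a$ form a \emph{trace}, which ends at $(0,y)$ and has weight $g_a(y)$.

Let $R_Y$ be the set of all anchors. For any other canonical interval $I$, let $R_I$ consist of the corners $(0,z)$ with $z\in I$ and the anchors of positive depth that take both of their steps as $y$ ranges over $I$. We call the members of $R_I$ the \emph{roots} of $I$. The traces of $a$ for all $y\in I$ coincide up to their first root, which we denote by $\rho_I(a)$. A similar contraction is used for multiple-source shortest paths in~\cite{dkpw}. If $I'$ is a child of $I$, then $R_{I'}\subseteq R_I$ and $\rho_{I'}=\rho_{I'}\circ\rho_I$. The intervals having a given anchor as a root form a downward path from $Y$, so
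\begin{equation}\label{eq:size}
\sum_I|R_I|=O(n\lambda^2).
\end{equation}

\begin{lemma}[Profile structure]\label{lem:profiles}
After $O(n\lambda^3)$ preprocessing, and in $O(n\lambda^2)$ space, the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $r\in R_I$ and a child $I'$ of $I$, the root $\rho_{I'}(r)$ is available in constant time. For an anchor $a$, the value $g_a(y)$ is computed in $O(\lambda)$ time. If it is nonnegative, a chain attaining it is listed in $O(\lambda+\ell)$ time.
\item The root $\rho_I(a)$ supports the anchor $a$ at every site of $I$. At each depth from $x(\rho_I(a))$ to $x(a)$, some corner agrees with $a$ on $I$.
\item For any corner $a$, in $O(\lambda^3)$ time we can split $Y$ into $O(\lambda)$ intervals and name for each an anchor of~\eqref{eq:corner} that attains $g_a$ throughout it.
\item For any corner $a$, site $y$ and depth $\xi\le x(a)$, some corner of depth $\xi$ supports $a$ at $y$. One is found in $O(\lambda)$ time, given the anchor that (c) assigns to $y$.
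\end{enumerate}
\end{lemma}
\begin{proof}
(a) For each $r\in R_I$ and each child $I'$, store a \emph{link} to $\rho_{I'}(r)$ with the weight of the corresponding piece of trace. Adding the link weights from $Y$ down to $\{y\}$ evaluates a profile.

The links of $(0,z)$ lead to the nearest site of $I'$ and are immediate. Process the other anchors $a$ by depth and then by height, so that both successors of $a$ are already finished. Binary search finds the site where $a$ switches steps in $O(\lambda^2)$ time. A link of $a$ into $I'$ is empty if $a\in R_{I'}$. Otherwise it is one step, followed by the links of that successor from $Y$ down to $I'$. The intervals with root $a$ lie on one path. Following both successors down this path therefore produces all links of $a$ with $O(\lambda)$ concatenations.

Attach the point of column $x$ to the step of weight $w_x$ in~\eqref{eq:anchor}. Along a trace these points decrease in both coordinates. If the trace has nonnegative weight, it has no step of weight $-W$, so they all lie above $y$. Store the point list of each link as a shared binary concatenation, omitting empty operands, as in~\cite{ggk,korogi}. Such a list is expanded in time linear in its length.

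(b) A step of weight $w$ from $a$ to $a'$ satisfies $g_a\ge g_{a'}+w$, with equality at each site that takes it. So $a'$ supports $a$ at those sites. If the step reduces the depth, then $w=0$ and $a'=(x',e)$ with $e\le z(a)$. In that case
\begin{equation}\label{eq:sandwich}
g_{a'}\le g_{\xi,e}\le g_a\qquad(x'\le\xi\le x(a)),
\end{equation}
and each $(\xi,e)$ supports $a$ at the same sites. Now apply transitivity along the common trace.

(c) Discard every anchor in~\eqref{eq:corner} that has a higher anchor of at least the same depth; its profile is dominated. The remaining ones have increasing heights and decreasing depths. By Lemma~\ref{lem:monge}, a later one is at least an earlier one exactly on a suffix of $Y$. The standard stack scan thus builds their upper envelope from $O(\lambda)$ crossing points, each found by binary search in $O(\lambda^2)$ time.

(d) Regard the move from $a$ to the given anchor as an initial step. It also satisfies~\eqref{eq:sandwich}, which settles the depths that it spans. For $\xi=0$ use $(0,y)$. For the other depths, label each step from depth $x$ to an anchor $(x',e)$ by the word consisting of $x-x'$ copies of the letter $e$. The word of a trace has one letter per positive depth, and by~\eqref{eq:sandwich} that letter is the height of a supporting corner. It remains to read a given letter from one of $O(\lambda)$ link words of known lengths.

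Each step needs $O(\lambda)$ doubling rules. Hence the concatenation of all link words has polynomial length and is generated by a grammar of size $O(n\lambda^2)$. Ganardi, Je\.z and Lohrey~\cite{gjl} convert, in linear time, a grammar of size $m$ generating a single word of length $L$ into an equivalent one of size $O(m)$ and depth $O(\log L)$. With stored lengths, this gives access to any letter in $O(\lambda)$ time.
\end{proof}

A half-turn exchanges the two sides and reverses both sites and heights. Thus Lemma~\ref{lem:profiles} holds for the left profiles too, and so does the equal-depth case of Lemma~\ref{lem:monge}: $f_{x,z'}-f_{x,z}$ is nondecreasing for $z'\ge z$. Only these facts are used below. Both sides use the same canonical intervals.

\subsection{The elimination test}
\paragraph{Types.} Break ties between sites by an arbitrary fixed order. The \emph{winner} of a function on a set of sites is its maximizer under this rule. Fix a canonical interval $I=[s,t]$ with lower child $I_1$ and upper child $I_2$, and put $I_3=(t,n]$, which may be empty. The \emph{type} $\chi(h)\in\{1,2,3\}$ is the index of the interval containing the winner of $h$ on $[s,n]$. If $y$ beats $y'$ under $h$ and $\delta(y)\ge\delta(y')$, then $y$ beats $y'$ under $h+\delta$. This gives three rules.
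\begin{enumerate}[label=(T\arabic*),leftmargin=3em]
\item If $\delta$ is nondecreasing on $[s,n]$, then $\chi(h+\delta)\ge\chi(h)$.
\item If $\delta$ attains its maximum over $[s,n]$ at the winner of $h$, then $h+\delta$ has the same winner.
\item If $\delta$ is nondecreasing on $I$, then $\chi(h)=2$ and $\chi(h+\delta)=1$ cannot both hold.
\end{enumerate}
Write $\sigma(h)=h(t)-h(s)$. The next lemma adapts an idea of~\cite{cgmw}, where a Voronoi cell is represented by a path to its last vertex.

\begin{lemma}[Certificates]\label{lem:cert}
Let $\phi$ be a function on $[s,n]$, and give each right corner $a$ the type $\chi(\phi+g_a)$. Let $D$ be the largest depth of a corner of type $2$, or $-1$ if there is none. There is a certificate of $O(1)$ words, containing $D$ and a number $\tau$, with these properties.
\begin{enumerate}[label=(\alph*)]
\item If $g$ agrees on $I$ with the profile of a corner of depth $D$, then the winner of $\phi+g$ on $I$ lies in $I_2$ if and only if $\sigma(g)\ge\tau$.
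\item For any $0\le\xi\le D$, a corner $(\xi,\zeta(\xi))$ of type $2$ is found in $O(\lambda)$ time.
\end{enumerate}
It is computed in $O(\lambda^3)$ time plus $O(\lambda^2)$ computations of the winner of some $\phi+g_a$ on $[s,n]$. The same holds for left corners.
\end{lemma}
\begin{proof}
At a fixed depth the type is nondecreasing in the height, by (T1). A binary search therefore finds the lowest corner of type $2$ at that depth, if one exists. By (T2), a corner supporting $a$ at the winner of $\phi+g_a$ has the same winner. So by Lemma~\ref{lem:profiles}(d), type $2$ occurs exactly at the depths $0,\dots,D$. An outer binary search finds $D$ and, if $D\ge0$, the lowest corner $a$ of type $2$ at depth $D$. Store $a$, its winner, the anchor assigned to that winner, and $\tau=\sigma(g_a)$. Lemma~\ref{lem:profiles}(d) gives (b).

For (a), let $b$ have depth $D$. If $z(b)\ge z(a)$, then $g_b-g_a$ is nondecreasing, so $\sigma(g_b)\ge\tau$ and the winner on $I$ lies in $I_2$. Otherwise $b$ has type $1$. Then $g_a-g_b$ is nondecreasing, and it is not constant on $I$ because the winners differ. Hence $\sigma(g_b)<\tau$.
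\end{proof}

\paragraph{One function for a class.} A certificate for $f_p$ would exclude one type of $f_p+g_q$ for every $q$. However, we can afford certificates only for roots, and anchors with the same root may have different profiles on $I_3$. We therefore bound a whole class by a single function.

For a left root $v$ of $I$, let $C_v=\{p:\rho_I(p)=v\}$, and let $X_v$ be the largest depth in $C_v$. Let $Z_v$ be the largest height for which $(X_v,Z_v)$ agrees with $v$ on $I$. If $Z_v<n$, put $c=(X_v,Z_v+1)$ and define
\begin{equation}\label{eq:hat}
\hat f_v(y)=\begin{cases}f_v(y)&s\le y\le t,\\ f_v(t)+f_c(y)-f_c(t)&t\le y\le n.\end{cases}
\end{equation}

\begin{lemma}[Class majorant]\label{lem:hat}
Suppose that $Z_v<n$.
\begin{enumerate}[label=(\alph*)]
\item For $p\in C_v$, the function $f_p-\hat f_v$ attains its maximum over $[s,n]$ at every site of $I$.
\item For $z>Z_v$, the function $f_{X_v,z}-\hat f_v$ is nondecreasing on $[s,n]$.
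\end{enumerate}
\end{lemma}
\begin{proof}
(a) The function is constant on $I$, so it suffices to prove $(f_c-f_p)(y)\ge(f_c-f_p)(t)$ for $y\ge t$. The difference $f_c-f_{X_v,Z_v}$ is nondecreasing and is not constant on $I$. Thus $\sigma(f_c)>\sigma(f_v)=\sigma(f_p)$. Since $x(p)\le X_v$, some corner $b$ of depth $x(p)$ supports $c$ at $t$. Comparing $f_c-f_b$ at $s$ and $t$ gives $\sigma(f_b)\ge\sigma(f_c)>\sigma(f_p)$. Hence $b$ is higher than $p$, and $f_b-f_p$ is nondecreasing. Adding $f_c-f_b$, which is minimal at $t$, proves the inequality.

(b) Up to constants, the function equals $f_{X_v,z}-f_{X_v,Z_v}$ on $[s,t]$ and $f_{X_v,z}-f_c$ on $[t,n]$. Both are nondecreasing.
\end{proof}

For every right root $u$ of $I$ we store the certificate $(D_u,\tau_u,\zeta_u)$ of $\phi=g_u$ over the left corners. For every left root $v$ we store $X_v$, $Z_v$ and, if $Z_v<n$, the certificate $(D_v,\tau_v,\zeta_v)$ of $\phi=\hat f_v$ over the right corners. By~\eqref{eq:size}, this takes $O(n\lambda^2)$ words over all $I$.

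\begin{lemma}[Elimination]\label{lem:test}
Given a left anchor $p$, a right anchor $q$ and their roots $v=\rho_I(p)$ and $u=\rho_I(q)$, we can return in $O(\lambda)$ time an index in $\{1,2,3\}$ different from $\chi(f_p+g_q)$.
\end{lemma}
\begin{proof}
Put $h=f_p+g_q$. It agrees on $I$ with $f_v+g_u$, and also with $\hat f_v+g_u$ and $\hat f_v+g_q$ when $\hat f_v$ is defined. Use the first of the following cases that applies.
\begin{enumerate}
\item \emph{$D_u<x(v)$. Return $2$.} If $h$ had type $2$, then so would $f_v+g_u$, by Lemma~\ref{lem:profiles}(b) and (T2). This contradicts the definition of $D_u$.
\item \emph{$D_u\le X_v$.} Lemma~\ref{lem:profiles}(b), applied to a deepest member of $C_v$, shows that $v$ agrees on $I$ with a corner of depth $D_u$. Comparing $\sigma(f_v)$ with $\tau_u$ reveals the child containing the winner of $h$ on $I$. \emph{Return the index of the other child.}
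\item \emph{$\zeta\le Z_v$, where $\zeta=\zeta_u(X_v)$. Return $1$.} The function $f_{X_v,\zeta}+g_u$ has type $2$. On $I$, up to a constant, $h$ is obtained from it by adding the nondecreasing function $f_{X_v,Z_v}-f_{X_v,\zeta}$. Apply (T3).
\end{enumerate}
In the remaining cases $Z_v<\zeta\le n$, so $\hat f_v$ is defined. Lemma~\ref{lem:hat}(b) and (T1) give
\begin{equation}\label{eq:key}
\chi(\hat f_v+g_u)\le\chi(f_{X_v,\zeta}+g_u)=2.
\end{equation}
\begin{enumerate}[start=4]
\item \emph{$D_v<x(u)$. Return $2$.} The type of $\hat f_v+g_u$ is not $2$, so by~\eqref{eq:key} it is $1$. Hence the winner of $h$ on $I$ lies in $I_1$.
\item \emph{$D_v\le x(q)$.} By Lemma~\ref{lem:profiles}(b), $q$ agrees on $I$ with a corner of depth $D_v$. Compare $\sigma(g_q)$ with $\tau_v$ and \emph{answer as in case 2}.
\item \emph{$z(q)\ge\zeta_v(x(q))$. Return $1$.} For $\hat f_v$, the corner $q$ is at least as high as a corner of type $2$ of the same depth. Apply (T3).
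\item \emph{Otherwise return $3$.} Now $q$ is below that corner, so $\chi(\hat f_v+g_q)\le2$ by (T1). The winner of $\hat f_v+g_q$ thus lies in $I$. By Lemma~\ref{lem:hat}(a) and (T2), it is also the winner of $h$.
\end{enumerate}
The procedure makes a constant number of profile evaluations and calls to Lemma~\ref{lem:cert}(b).
\end{proof}

We call this the \emph{upward test} at $I$. Reversing the order of both sites and heights preserves every fact used in it. This gives a \emph{downward test}, with $[0,s)$ in the role of $I_3$ and with the same rule for ties.

\subsection{Construction and search}
\paragraph{From corners to anchors.} For arbitrary corners $p,q$, overlay their two partitions from Lemma~\ref{lem:profiles}(c). We obtain $O(\lambda)$ pairs of anchors. The profile sum of each pair is at most $f_p+g_q$, and at every site some pair attains equality. Therefore the winner of $f_p+g_q$ on any set is the best of the winners of these pairs on that set.

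\begin{lemma}[Building the tests]\label{lem:build}
The data for all upward and downward tests can be computed in $O(n\lambda^8)$ time.
\end{lemma}
\begin{proof}
By symmetry we treat the upward tests. The depths $X_v$ are obtained by propagating maxima along the links, from $Y$ downward. At depth $X_v$, the value $\sigma(f_{X_v,z})$ is nondecreasing in $z$, and equal values imply agreement on $I$. So $Z_v$ is found by binary search in $O(\lambda^3)$ time, using~\eqref{eq:corner} for evaluations.

Process the intervals $I=[s,t]$ by decreasing $s$, and by increasing length for equal $s$. When $I$ is reached, the tests are ready for all canonical intervals inside $I_1$, $I_2$ or $I_3$. We claim that they yield the winner of an anchor pair on $S=[s,n]$ or $S=I_3$ in $O(\lambda^3)$ time.

Keep a list of disjoint intervals, each with the two roots of the pair. Initially the list is the canonical decomposition of $I_3$, preceded by $I_1,I_2$ if $S=[s,n]$. Let $J$ be its lowest interval. If $J$ is a singleton, evaluate it, save it and delete it from the list. Otherwise run the test at $J$. On answer $1$ or $2$, replace $J$ by the child that was not excluded. On answer $3$, replace the whole list by the two children of $J$. While the winner on $S$ is in the list, it is also the winner on $[\min J,n]$, so no test discards it. It is thus the best saved site.

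Each deletion is preceded by $O(\lambda)$ tests. There are $O(\lambda)$ deletions before the first answer $3$. After that answer every deletion leaves at most one interval, and the intervals left by successive deletions are strictly nested. So there are $O(\lambda)$ deletions and $O(\lambda^2)$ tests in all, which proves the claim. For a pair of arbitrary corners the cost becomes $O(\lambda^4)$.

This supplies the winners needed for the certificate of $g_u$. For $\hat f_v+g_a$, compute the winner of $f_v+g_a$ on $[s,n]$ and, if $I_3\ne\varnothing$, the winner of $f_c+g_a$ on $I_3$. If the required winner lies in $I$, it is the first of these, by (T2) and Lemma~\ref{lem:hat}(a) with $p=v$. Otherwise it is the second, by~\eqref{eq:hat}. Evaluating $\hat f_v+g_a$ at both decides between them. Each of the $O(n\lambda^2)$ certificates therefore costs $O(\lambda^6)$ time.
\end{proof}

\begin{lemma}[Two-candidate search]\label{lem:search}
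The winner on $Y$ of a pair of anchors is found with $O(\lambda)$ tests, and hence in $O(\lambda^2)$ time.
\end{lemma}
\begin{proof}
Maintain at most two disjoint canonical intervals whose union contains the winner, together with their roots. Start with $Y$. Let $J$ be a non-singleton candidate nearest to the top of the tree. If it is the only candidate, replace it by its children. Otherwise run the upward or the downward test at $J$, according as the other candidate is above or below $J$. The range of that test contains both candidates, so its winner is the winner on $Y$. The answer excludes a child of $J$ or the other candidate; keep the remaining two of these three intervals. The levels are handled from the top down, and at most two intervals of each level are split. When only singletons remain, evaluate and compare them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemmas~\ref{lem:profiles} and~\ref{lem:build} at every cut. A point belongs to $O(\lambda)$ nodes of the column tree, so the total time is $O(n\lambda^9)$ and the space is $O(n\lambda^3)$. For a query, find its cut and its local corners by binary search. Reduce~\eqref{eq:query} to $O(\lambda)$ anchor pairs and apply Lemma~\ref{lem:search} to each. This takes $O(\lambda^3)$ time. At the winning site both profiles of the best pair are nonnegative. Its anchors come from~\eqref{eq:corner}, so their chains lie in the rectangle. Lemma~\ref{lem:profiles}(a) lists the two chains in $O(\lambda+\ell)$ time, and their concatenation is optimal.
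\end{proof}

\section{Substring alignment and related queries}
\begin{theorem}\label{thm:align}
Let $A,B$ be nonempty strings with nonnegative deletion, insertion and substitution costs, and put $n=|A||B|$. After deterministic preprocessing in $\widetilde O(n)$ time and $O(n\lambda^3)$ space, the optimal alignment cost of any substring of $A$ and any substring of $B$ is returned in $O(\lambda^3)$ time.
\end{theorem}
\begin{proof}
Give $(i,j)$ the weight $\operatorname{del}(A[i])+\operatorname{ins}(B[j])-\operatorname{sub}(A[i],B[j])$. An alignment of two substrings is a strict chain of aligned pairs in their rectangle. Its cost is that of deleting the first substring and inserting the second, minus the weight of the chain. Pairs of nonpositive weight can be omitted. Use prefix sums and Theorem~\ref{thm:main}.
\end{proof}

\paragraph{Sparse LCS lengths.} For longest common subsequences the points are the $P$ pairs of equal symbols, with unit weights. They are listed by sorting the symbols. Thus $\widetilde O(|A|+|B|+P)$ preprocessing gives substring--substring LCS lengths in polylogarithmic time. In~\cite[Section 3]{dd} the query time grows with the answer, and in~\cite{cgmw} the preprocessing covers the full grid.

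\paragraph{Few colors.} With $C$ colors, build one structure per color and expand only the best answer. Weighted colored rectangle queries then take $\widetilde O(n+CQ)+O(K)$ time in total. For $Q=\Theta(n)$ this improves on~\cite[Theorem 5.2]{dd} whenever $C\le n^{1/2-\varepsilon}$ for a fixed $\varepsilon>0$.

\section{Exact distances in undirected planar graphs}\label{sec:planar}
\begin{theorem}\label{thm:planar}
Every undirected planar graph with $n$ vertices and nonnegative edge lengths has an exact distance oracle with $O(n\lambda^2)$ space and $O(\lambda^3)$ query time. It can be built deterministically in polynomial time.
\end{theorem}

\paragraph{Sites on a face.} Let $H$ be a connected plane graph of size $O(n)$. Its \emph{sites} are some vertices of degree one on the outer face, identified in their order along that face with an integer interval $Y$. Make shortest paths unique by a symbolic perturbation, and let $T_y$ be the shortest-path tree rooted at the site $y$. We use two known facts about these trees~\cite{klein,cce}; for the queries see~\cite[Section 5]{gmww} and~\cite[Section 2]{mp}. First, consecutive trees differ in $O(n)$ parent pointers in total. Second, a structure of size $O(n\lambda)$, built in polynomial time, supports root distances, ancestor tests and comparisons in the planar preorder of any $T_y$ in $O(\lambda)$ time.

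For a non-site vertex $p$ put $f_p(y)=d_H(p,y)$. In this section winners are \emph{minimizers}, again with a fixed order for ties. For a canonical interval $I\ne Y$ with children $I_1,I_2$, put $I_3=Y\setminus I$. The type of a function is the index of the set containing its winner on $Y$. The following is a grouped version of the point-location step of~\cite[Section 4]{gmww}.

\begin{lemma}[Tripods]\label{lem:tripod}
Let $\phi$ be a function on $Y$. Give each non-site vertex $a$ the type of $\phi+f_a$, and each site in $I_j$ the type $j$. The vertices can be partitioned into legs $L_1,L_2,L_3$ and sectors $S_1,S_2,S_3$ as follows.
\begin{enumerate}[label=(\alph*)]
\item $L_j$ is a path from the root in some $T_{y_j}$ with $y_j\in I_j$, and all its vertices have type $j$.
\item $S_j$ has no vertex of type $j$, and every edge leaving $S_j$ ends on a leg other than $L_j$.
\item From $O(1)$ words, computed in polynomial time, the leg or sector containing a given non-site vertex is found in $O(\lambda)$ time.
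\end{enumerate}
\end{lemma}
\begin{proof}
If a non-site vertex $b$ lies on the path to $a$ in $T_y$, then $f_a\le f_b+d_H(a,b)$ with equality at $y$. Thus $y$ beats at $b$ every site that it beats at $a$. In particular, the path to a vertex from its winner has a single type.

Join consecutive sites by auxiliary edges to form a cycle enclosing $H$, and triangulate the disc with further auxiliary edges. The three types occupy three arcs of the cycle. By Sperner's lemma some triangle has vertices of all three types. Let $L_j$ be the path to its vertex of type $j$ from that vertex's winner $y_j$; if the vertex is a site, take it as $y_j$ and let the path be trivial. The legs are disjoint. Extended to a common point inside the triangle, they cut the disc into three regions. Let $S_j$ be the set of vertices, other than leg vertices, in the region not bordered by $L_j$. An edge can leave that region only at one of the other two legs. Its boundary arc contains no site of $I_j$, so no path of type $j$ from a site can reach it. This proves (a) and (b).

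For (c), let $y_j$ be the winner of $\phi+f_a$ among $y_1,y_2,y_3$. By the first paragraph, the path to $a$ in $T_{y_j}$ avoids the other two legs. So $a$ lies on $L_j$, which is an ancestor test, or in the sector on the side where this path leaves the extended leg. View the extension as an extra leaf of $T_{y_j}$ and store its predecessor in preorder. One preorder comparison then gives the side. Besides these three predecessors we store the ends of the legs, their orientation and the values $\phi(y_j)$.
\end{proof}

\begin{lemma}[Two graphs with common sites]\label{lem:pair}
Let $H'$ be a second such graph with the same index set $Y$, and put $g_q(y)=d_{H'}(q,y)$. A structure of size $O(n\lambda)$, built in polynomial time, returns $\min_y(f_p(y)+g_q(y))$ for non-site vertices $p,q$ in $O(\lambda^2)$ time.
\end{lemma}
\begin{proof}
For $|I|\ge2$, call a non-site vertex a root of $I$ if its parent in $T_y$ varies over $y\in I$. The neighbor of each site of $I$ is a root. Hence the tree paths from $p$ to the sites of $I$ coincide up to a first root $\rho_I(p)$. Every root of $I$ changes its parent between two consecutive sites of $I$, so there are $O(n\lambda)$ roots over all intervals. In both graphs, store $\rho_Y$ and the links between roots of successive levels. As in Lemma~\ref{lem:search}, it now suffices to exclude one type of $h=f_p+g_q$ in $O(\lambda)$ time at each non-singleton $I\ne Y$.

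For a root $v$ in $H$ let $C_v=\rho_I^{-1}(v)$ and
\[
\hat f_v=\min_{p'\in C_v}\bigl(f_{p'}-d_H(p',v)\bigr).
\]
For $p\in C_v$ and $u=\rho_I(q)$ we have
\begin{equation}\label{eq:planar}
\hat f_v\le f_p-d_H(p,v)\le f_v,\qquad g_q-d_{H'}(q,u)\le g_u,
\end{equation}
with equality throughout on $I$. Store the tripod of $\hat f_v$ in $H'$ for every root $v$ in $H$, and the tripod of $g_u$ in $H$ for every root $u$ in $H'$.

If a root lies in the sector $S_3$ of a tripod, then so does its whole class. Otherwise the path from some member to the root would meet $L_1$ or $L_2$. That path belongs to both $T_{y_1}$ and $T_{y_2}$, so the root would be an ancestor of a leg vertex and would itself lie on the leg.

Given $p,q$ with roots $v,u$, locate $v$ in the tripod of $g_u$ and $u$ in the tripod of $\hat f_v$. Use the first case that applies.
\begin{enumerate}
\item \emph{One of $v,u$ lies on $L_j$ with $j\in\{1,2\}$.} The winner of $h$ on $I$ then lies in $I_j$. Return $3-j$.
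\item \emph{$v\notin S_3$.} Its position in $S_1$, $S_2$ or $L_3$ gives an index $j\in\{1,2\}$ that is not the type of $f_v+g_u$. By~\eqref{eq:planar}, if the winner of $h$ lies in $I$, it is also the winner of $f_v+g_u$. Return $j$.
\item \emph{$u\in S_3$.} Then $q\in S_3$, so the winner of $\hat f_v+g_q$ lies in $I$. By~\eqref{eq:planar} it is the winner of $h$. Return $3$.
\item \emph{$v\in S_3$ and $u\in S_1\cup S_2\cup L_3$.} As $C_v\subseteq S_3$, every $f_{p'}+g_u$ with $p'\in C_v$ has its winner in $I$. These functions agree on $I$, so they share one winner, which is then the winner of $\hat f_v+g_u$. The position of $u$ excludes a type $j\in\{1,2\}$ for that function. So its winner, which is the winner of $h$ on $I$, lies in $I_{3-j}$. Return $j$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
A connected planar graph $G$ has two shortest paths whose removal leaves components with at most two thirds of its vertices, and they can be found in polynomial time~\cite{lt,thorup}. Remove them and recurse on the components. The recursion has depth $O(\lambda)$, and the graphs on one level are disjoint.

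Let $\Pi=\pi_0\cdots\pi_k$ be one of the two paths of a graph $G$ in the recursion. Cut $G$ open along $\Pi$ by doubling its edges and inner vertices, and make the new face the outer face (for $k=0$ use any face at $\pi_0$). Form $H^1$ by attaching a site $y$, with an edge of length zero in that face, to each $\pi_y$ on the first copy of $\Pi$. Form $H^2$ in the same way from the second copy. A shortest path in $G$ from $p$ to $\pi_y$ may be assumed to follow $\Pi$ after first meeting it, because $G$ is undirected. Therefore
\[
d_G(p,\pi_y)=\min\{d_{H^1}(p,y),\,d_{H^2}(p,y)\},
\]
where a doubled vertex $p$ is represented by either copy. Four instances of Lemma~\ref{lem:pair} give $\min_y\bigl(d_G(p,\pi_y)+d_G(\pi_y,q)\bigr)$.

A query takes the minimum of these values over both paths of each of the $O(\lambda)$ graphs containing $p$ and $q$; if there is no such graph, the distance is infinite. Each value is the length of a walk from $p$ to $q$. A fixed shortest path stays in one component until a removed path first meets it, and there the value equals its length. Summing the bounds of Lemma~\ref{lem:pair} over the levels completes the proof.
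\end{proof}

We leave open whether this oracle can be built in near-linear time, and whether it extends to directed planar graphs.

\paragraph{Use of generative AI.} This paper was produced by an AI model. Its proofs have not been refereed or machine-checked.

\end{document}
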